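\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\e}{\varepsilon}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}[prop]{Remark}

\title[Boundedness for movable polarizations]{$J$-equation and boundedness of semistable sheaves for movable polarizations}
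\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D20; Secondary 14J60, 53C07}
\keywords{semistable sheaf, boundedness, movable curve class, $J$-equation, multi-Gieseker stability}

\begin{document}

\begin{abstract}
We ask for which classes $\alpha$ in the interior of the movable cone of curves the $\alpha$-semistable torsion-free sheaves with a given Chern character form a bounded family. We prove boundedness when $\alpha$ is the linearization of the $J$-equation at a solution, and we determine the interior of the set of bounded classes on every projective threefold. In general boundedness is false. In particular, the boundedness assumption of Greb--Ross--Toma for multi-Gieseker stability fails in every dimension $n\geq 4$ and every rank $r\geq 3$. For vector bundles, we prove boundedness for every $\alpha$.
\end{abstract}

\maketitle
\tableofcontents

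\section{Introduction}
Let $X$ be a smooth complex projective variety of dimension $n\geq 3$, and let $N^\ast(X)$ be the ring of real cycles modulo numerical equivalence. We write $\cM(X)\subset N_1(X)=N^{n-1}(X)$ for the open cone of curve classes which are positive on every non-zero pseudo-effective divisor class. By \cite{BDPP13}, this is the interior of the movable cone. Each $\alpha\in\cM(X)$ defines a slope
\[
\mu_\alpha(E):=\frac{c_1(E)\cdot\alpha}{\rank E},
\]
and hence a notion of (semi)stability for torsion-free sheaves. We call $\alpha$ \emph{bounded} if, for every $v\in N^\ast(X)$, the $\alpha$-semistable torsion-free sheaves with $\ch(E)=v$ form a bounded family. This is the first requirement for a moduli space of finite type.

Classically, $\alpha=H^{n-1}$ is bounded for every ample line bundle $H$ (see \cite{HL10}). More general classes are needed in birational geometry \cite{CP11,GKP16} and in wall-crossing \cite{GT17}. For ample line bundles $L_j$ and weights $\sigma_j>0$, Greb--Ross--Toma \cite{GRT16} introduced \emph{multi-Gieseker stability}. It is defined by the polynomial $\sum_j\sigma_j\chi(E\otimes L_j^k)$ and refines slope stability for $\alpha=\sum_j\sigma_jL_j^{n-1}$. They constructed projective moduli spaces under the assumption of boundedness. They verified this assumption when $n\leq 3$, when the rank is at most $2$, and when the Picard number is at most $2$. Boundedness is also a standing assumption in \cite{MPT}, and further cases were proved in \cite{PRT25}. To our knowledge it has remained open whether every class in $\cM(X)$ is bounded, and also whether the assumption of \cite{GRT16} always holds.

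Polarizations which are not powers of ample classes also arise from non-linear equations. Let $L$ be an ample line bundle and $\omega$ a K\"ahler form with $[\omega]\in N^1(X)$, scaled so that $n[\omega]\cdot L^{n-1}=L^n$. Suppose that a K\"ahler form $\chi\in c_1(L)$ solves the $J$-equation
\begin{equation}\label{J}
\chi^n=n\,\omega\wedge\chi^{n-1}.
\end{equation}
Takahashi \cite[Section 6.2]{Tak21} observed that the $J$-equation on a twisted bundle $E\otimes L^k$ converges, as $k\to\infty$, to a Hermitian--Einstein equation on $E$. The polarization in the limit is the linearization of \eqref{J} at $\chi$. Keeping one more term in the expansion, we have
\begin{equation}\label{expansion}
\frac1n(k\chi+F)^n-k\omega(k\chi+F)^{n-1}=k^{n-1}\eta F+\frac{n-1}{2}k^{n-2}\,\Omega F^2+O(k^{n-3}),
\end{equation}
where $F$ is the curvature of $E$ and
\begin{equation}\label{eta Omega}
\eta:=\chi^{n-1}-(n-1)\omega\wedge\chi^{n-2},\qquad \Omega:=\chi^{n-2}-(n-2)\omega\wedge\chi^{n-3}.
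\end{equation}
We call $[\eta]$ a \emph{$J$-polarization}.

In this paper we study the boundedness problem, both for these polarizations and in general. A $J$-polarization comes with a second variation $\Omega$, which is negative on the classes of degree zero, and this is what bounds the semistable sheaves. For certain other polarizations, we use large powers of line bundles of degree zero and obtain unbounded families.

\subsection{Main results}
We write $\Delta(E):=c_1(E)^2-2\rank(E)\ch_2(E)$ for the discriminant. The first theorem concerns the polarizations just described.

\begin{thm}\label{thm J}
Every $J$-polarization $[\eta]$ lies in $\cM(X)$ and is bounded. Moreover, $\Delta(E)\cdot[\Omega]\geq 0$ for every $[\eta]$-semistable torsion-free sheaf $E$.
\end{thm}

The hypothesis is numerical. By \cite{Che21,DP21,Son20}, the equation \eqref{J} is solvable if and only if
\begin{equation}\label{NM}
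\big(L^p-p[\omega]\cdot L^{p-1}\big)\cdot Y>0
\end{equation}
for every subvariety $Y\subset X$ of dimension $0<p<n$.

On a threefold, consider instead the quadratic equation $\omega\wedge F^2=c\,\omega^3$ with $[\omega]=H$ (see \cite{FZZ26} for its solvability). Its linearization at a class $\beta$ is a multiple of $H\cdot\beta$, and its second variation is a multiple of $H$. These linearizations account for the whole interior of the set of bounded classes.

\begin{thm}\label{thm threefold}
Let $X$ be a smooth projective threefold and $\alpha\in\cM(X)$. Then the following are equivalent:
\begin{enumerate}
\item Every class in some neighborhood of $\alpha$ is bounded.
\item We have $\alpha=H\cdot\beta$ for an ample class $H$ and a class $\beta\in N^1(X)$ with $H\cdot\beta^2>0$.
\end{enumerate}
\end{thm}

The implication (2)$\Rightarrow$(1) is known \cite[Theorem 6.8]{GRT16}, and the new point is the converse. We do not decide the classes on the boundary of this region. The construction behind the converse answers both of the above questions in the negative.

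\begin{thm}\label{thm counter}
\leavevmode
\begin{enumerate}
\item Let $X$ be the blow-up of $\P^3$ at five points in linearly general position. There is a class $\alpha\in\cM(X)$ such that, for every $r\geq 2$, some family of $\alpha$-stable torsion-free sheaves of rank $r$ with the same Chern character is unbounded.
\item For every $n\geq 4$ there are a smooth projective toric $n$-fold $X$ and ample line bundles $L_1,L_2$ on $X$ with the following property. For every $r\geq 3$, some family of $(L_1^{n-1}+L_2^{n-1})$-stable torsion-free sheaves of rank $r$ with the same Chern character is unbounded.
\end{enumerate}
\end{thm}

Slope stable sheaves are multi-Gieseker stable, and on a smooth projective toric variety the Chern character in $N^\ast(X)$ determines the topological type. So (2) disproves the boundedness assumption of \cite{GRT16} for $\sigma=(1,1)$. By the positive results of \cite{GRT16}, neither $n\geq 4$ nor $r\geq 3$ can be weakened.

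Finally, we show that the failure is caused only by sheaves which are not locally free.

\begin{thm}\label{thm bundles}
Let $X$ be a smooth projective variety, $K\subset\cM(X)$ a compact set and $v\in N^\ast(X)$. Then the vector bundles $E$ with $\ch(E)=v$ which are $\alpha$-semistable for some $\alpha\in K$ form a bounded family.
\end{thm}

\subsection{Relation to the work of Greb--Ross--Toma and Pavel--Ross--Toma}
The classes $H^{n-2}\cdot\beta$ with $H$ ample and $H^{n-2}\cdot\beta^2>0$ are treated in \cite[Theorem 6.8]{GRT16}. In Section \ref{sec product} we give a $J$-polarization which is not of this form. Pavel--Ross--Toma \cite{PRT25} introduced Hodge--Riemann pairs and Bogomolov pairs of classes, and deduced boundedness from paths of such pairs. They applied this to Schur polynomials in K\"ahler classes. In their language, condition (2) of Theorem \ref{thm threefold} says that $(\alpha,H)$ is a Hodge--Riemann pair. The Bogomolov inequality for vector bundles with respect to pointwise Hodge--Riemann forms is in \cite{CW24}. The Hodge index inequality for the pair \eqref{eta Omega} appears in \cite{Liu26} (see also \cite{FM26}).

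Our comparison of two polarizations (Lemma \ref{comparison}) is a variant of Langer's change of polarization argument \cite{Lan04,Lan22}. The proof of Theorem \ref{thm bundles} combines it with the variational description of movable classes of Lehmann--Xiao \cite{LX19}, and with an estimate modelled on the orthogonality theorem of \cite{BDPP13}. Bogomolov inequalities for big classes are studied in \cite{IJZ25}.

\subsection{Organization of the paper}
Section \ref{sec prelim} contains the comparison lemma, on which all the positive results rest. In Section \ref{sec J} we apply it to the $J$-equation (Theorem \ref{thm J}). Section \ref{sec unbounded} gives a general construction of unbounded families, and in Section \ref{sec threefold} we deduce Theorem \ref{thm threefold} from it. Section \ref{sec examples} has three examples, the first two of which prove Theorem \ref{thm counter}. In Section \ref{sec bundles} we treat vector bundles (Theorem \ref{thm bundles}).

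\section{Preliminaries}\label{sec prelim}
\subsection{Slope stability}
We use the same letter for a line bundle and its class, and fix a norm on $N^\ast(X)$. A class in $N^p(X)$ is \emph{big} if it lies in the interior of the cone generated by subvarieties of codimension $p$.

Let $\gamma$ be a non-zero class in the closure of $\cM(X)$. Harder--Narasimhan filtrations with respect to $\gamma$ exist by \cite{GKP16}. For a torsion-free sheaf $E$ of rank $r$, we set
\[
\nu(S):=c_1(S)-\frac{\rank S}{r}\,c_1(E)\quad(S\subset E),\qquad \delta_\gamma(E):=\max_{S\subset E}\gamma\cdot\nu(S)\geq 0.
\]
The maximum is attained by a term of the Harder--Narasimhan filtration, and it is zero exactly when $E$ is $\gamma$-semistable. We use two standard results.
\begin{itemize}
\item[(F1)] Let $H$ be ample. A family of torsion-free sheaves with fixed Chern character is bounded if and only if $\delta_{H^{n-1}}$ is bounded on it \cite[Theorem 3.3.7]{HL10}.
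\item[(F2)] Let $D_1,\ldots,D_{n-1}$ be nef rational classes with $\gamma=D_1\cdots D_{n-1}\neq 0$. Then $\Delta(G)\cdot D_2\cdots D_{n-1}\geq 0$ for every $\gamma$-semistable torsion-free sheaf $G$ \cite[Theorem 3.2]{Lan04}.
\end{itemize}
Suppose that $E$ has a filtration with torsion-free quotients $G_i$ of rank $r_i$, and put $\xi_i:=c_1(G_i)/r_i-c_1(E)/r$. The additivity of the Chern character gives $\sum r_i\xi_i=0$ and
\begin{equation}\label{Delta}
\frac{\Delta(E)}{r}=\sum_i\frac{\Delta(G_i)}{r_i}-\sum_ir_i\xi_i^2.
\end{equation}

\subsection{Comparison of two polarizations}
\begin{lem}\label{comparison}
Let $\gamma_0,\gamma_1$ be non-zero classes in the closure of $\cM(X)$, and let $\Omega\in N^{n-2}(X)$ and $a,b>0$. Assume the following:
\begin{itemize}
\item[(H)] $\Omega\cdot\xi^2\leq 2a(\gamma_0\cdot\xi)(\gamma_1\cdot\xi)-b(\gamma_1\cdot\xi)^2$ for all $\xi\in N^1(X)$.
\item[(B)] $\Delta(G)\cdot\Omega\geq 0$ for all $\gamma_1$-semistable torsion-free sheaves $G$.
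\end{itemize}
Then every torsion-free sheaf $E$ of rank $r$ satisfies
\[
\delta_{\gamma_1}(E)\leq\frac{4ar}{b}\,\delta_{\gamma_0}(E)+\Big(\frac{2r}{b}\,|\Delta(E)\cdot\Omega|\Big)^{1/2}.
\]
If $E$ is $\gamma_0$-semistable, then $\Delta(E)\cdot\Omega\geq 0$.
\end{lem}
\begin{proof}
Let $E_1\subset\cdots\subset E_\ell=E$ be the Harder--Narasimhan filtration for $\gamma_1$. The numbers $m_i:=\gamma_1\cdot\xi_i$ decrease, and $m_1\geq 0\geq m_\ell$. Set $w:=m_1-m_\ell$. Then $\delta_{\gamma_1}(E)\leq rw$ and $\sum r_im_i^2\geq w^2/2$. Summation by parts gives
\[
\sum_ir_i(\gamma_0\cdot\xi_i)m_i=\sum_{i<\ell}\big(\gamma_0\cdot\nu(E_i)\big)(m_i-m_{i+1})\leq\delta_{\gamma_0}(E)\,w.
\]
By \eqref{Delta}, (B) and (H), we obtain
\[
-\frac{\Delta(E)\cdot\Omega}{r}\leq\sum_ir_i\,\Omega\cdot\xi_i^2\leq 2a\,\delta_{\gamma_0}(E)\,w-\frac b2w^2.
\]
Both assertions follow from this inequality.
\end{proof}

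\begin{lem}\label{nef}
Let $\Omega$ be a product of $n-2$ nef rational classes, $H$ a nef rational class and $\beta\in N^1(X)$. Assume that $\Omega H\beta>0$ and $\Omega\beta^2>0$. Then (H) and (B) hold for
\[
\gamma_0=\Omega\beta,\qquad\gamma_1=\Omega H,\qquad a=\frac{1}{\Omega H\beta},\qquad b=\frac{\Omega\beta^2}{(\Omega H\beta)^2}.
\]
\end{lem}
\begin{proof}
Condition (B) is (F2). The class $\xi':=\xi-a(\gamma_1\cdot\xi)\beta$ satisfies $\Omega H\xi'=0$. Hence $\Omega\xi'^2\leq 0$ by the Hodge index theorem, and this is (H).
\end{proof}

\begin{rk}
A Hodge index property alone does not imply a Bogomolov inequality. On the Grassmannian $\mathrm{Gr}(2,4)$, the class $\Omega=\sigma_2+\e\sigma_{1,1}$ lies in the interior of the nef cone for $\e>0$. The Hodge--Riemann condition is vacuous, since the Picard number is $1$. The tautological bundle $S$ is stable, but $\Delta(S)\cdot\Omega=(3\sigma_{1,1}-\sigma_2)\cdot\Omega=3\e-1$, which is negative for $\e<1/3$. So the conjecture of \cite{PRT25} that every Hodge--Riemann pair is a Bogomolov pair needs an additional hypothesis. For $J$-polarizations we obtain (B) from the equation itself.
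\end{rk}

\section{$J$-polarizations}\label{sec J}
Let $\chi$ solve \eqref{J}. At a given point, choose coordinates with $\chi=\sum e_i$ and $\omega=\sum\mu_ie_i$, where $e_i:=\sqrt{-1}\,dz^i\wedge d\bar z^i$. Then $\mu_i\geq\mu_0$ for a constant $\mu_0>0$ independent of the point, and \eqref{J} says that $\sum\mu_i=1$. Therefore
\begin{equation}\label{diagonal}
\eta=(n-1)!\sum_i\mu_i\prod_{k\neq i}e_k,\qquad\Omega=(n-2)!\sum_{i<j}(\mu_i+\mu_j)\prod_{k\neq i,j}e_k.
\end{equation}
In particular, $\eta$ is a strictly positive closed form, so $[\eta]\in\cM(X)$. Also, $\Omega$ has non-negative integral over every subvariety of codimension $2$.

Let $\Phi=\sqrt{-1}\sum\Phi_{ij}\,dz^i\wedge d\bar z^j$ be a matrix-valued form with $\Phi_{ij}^\ast=\Phi_{ji}$, and put $dV:=\chi^n/n!$. From \eqref{diagonal} we get
\begin{equation}\label{pointwise}
\begin{aligned}
\Omega\wedge\Tr\Phi^2&=(n-2)!\sum_{i,j}(\mu_i+\mu_j)\big(\Tr(\Phi_{ii}\Phi_{jj})-|\Phi_{ij}|^2\big)\,dV\\
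&=2(n-2)!\bigg[\Tr\Big(\sum_i\mu_i\Phi_{ii}\sum_j\Phi_{jj}\Big)-\sum_{i,j}\mu_i|\Phi_{ij}|^2\bigg]dV.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm J}]
We verify the hypotheses of Lemma \ref{comparison} for $\gamma_0=[\eta]$, $\gamma_1=L^{n-1}$ and $[\Omega]$. The theorem then follows from that lemma and (F1).

For (H), represent $\xi\in N^1(X)$ by its $\chi$-harmonic form $\Phi$. The trace $\tau:=\sum_j\Phi_{jj}$ is the constant $n(\gamma_1\cdot\xi)/L^n$. We also have
\[
\gamma_0\cdot\xi=(n-1)!\int_X\sum_i\mu_i\Phi_{ii}\,dV,\qquad\sum_{i,j}\mu_i|\Phi_{ij}|^2\geq\frac{\mu_0\tau^2}{n}.
\]
Integrating \eqref{pointwise}, we obtain (H) with
\[
a=\frac{n}{(n-1)L^n},\qquad b=\frac{2\mu_0}{(n-1)L^n}.
\]

For (B), first let $G$ be reflexive and $L^{n-1}$-stable. By Bando--Siu \cite{BS94}, it carries an admissible Hermitian--Einstein metric with respect to $\chi$. Let $\Phi$ be the curvature of the induced metric on the reflexive sheaf $\End G$, normalized so that $\frac12\Tr\Phi^2$ is the second Chern character form. Then $\sum_j\Phi_{jj}=0$. For an admissible metric on a reflexive sheaf, this form defines a closed current representing $\ch_2$ \cite[Section 3]{SW15}. Since $G$ is locally free outside codimension $3$, we have $\ch_2(\End G)=-\Delta(G)$. Hence \eqref{pointwise} gives
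\[
\Delta(G)\cdot[\Omega]=(n-2)!\int_X\sum_{i,j}\mu_i|\Phi_{ij}|^2\,dV\geq 0.
\]
If $G$ is stable and torsion-free, then $G^{\ast\ast}$ is stable and $\Delta(G)-\Delta(G^{\ast\ast})$ is effective, so the inequality still holds. If $G$ is semistable, apply \eqref{Delta} to a Jordan--H\"older filtration. Then $\gamma_1\cdot\xi_i=0$, so $[\Omega]\cdot\xi_i^2\leq 0$ by (H). This proves (B).
\end{proof}

\section{Construction of unbounded families}\label{sec unbounded}
Throughout this section we assume that the ring $N^\ast(X)$ is generated by $N^1(X)$. This holds for toric varieties. It also holds for threefolds, by the Hodge index theorem. We will prove the following.

\begin{prop}\label{unbounded}
Let $\alpha\in\cM(X)$. Let $\xi_1,\ldots,\xi_r\in N^1(X)$ be pairwise distinct classes such that
\[
\alpha\cdot\xi_i=0,\qquad\sum_i\xi_i=0,\qquad B:=\frac12\sum_i\xi_i^2\ \text{ is big}.
\]
Then there is an unbounded family of $\alpha$-stable torsion-free sheaves of rank $r$ with the same Chern character.
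\end{prop}

The sheaves will be subsheaves of a sum of line bundles whose classes are close to $m\xi_i$, where $m\to\infty$. All implied constants below are independent of $m$. We fix a very ample line bundle $H$, and write $x_l$ for the degree $l$ part of $x\in N^\ast(X)$.

We will use the following fact twice. Let $\fa$ be an ideal sheaf, and let $Y$ be cut out by general sections of globally generated line bundles. These sections form a regular sequence on $\cO_X$ and on $\cO_X/\fa$, so the higher Tor sheaves of $\cO_X/\fa$ and $\cO_Y$ vanish. Consequently
\begin{equation}\label{tor}
\ch(\fa\cdot\cO_Y)=\ch(\fa)\ch(\cO_Y),\qquad\ch(\fa\cdot I_Y)=\ch(\fa)\ch(I_Y).
\end{equation}

\subsection{Correction of the Chern character}
The next lemma is in the spirit of the Macaulay--Gotzmann description of Hilbert polynomials.

\begin{lem}\label{correction}
Let $B\in N^2(X)$ be big. Let $u,v\in N^\ast(X)$ depend on $m$ and satisfy
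\[
u_0=1,\qquad u_l,v_l=O(m^l),\qquad(u+v)_1=O(1),\qquad(u+v)_2=m^2B+O(m).
\]
Then for infinitely many $m$ there is an ideal sheaf $\fa$, cosupported in codimension at least $2$, such that $u\ch(\fa)+v=O(1)$.
\end{lem}
\begin{proof}
Let $\cC^k\subset N^k(X)$ be the convex cone generated by products of $k$ very ample classes. The class $H^k$ lies in its interior. Indeed, suppose that a linear functional is non-negative on $\cC^k$ and zero at $H^k$. It defines a multilinear function on $N^1(X)^k$ with local minimum $0$ at $(H,\ldots,H)$. Such a function is identically zero. So the functional is zero, because products of divisors span $N^k(X)$.

Set $d_l:=m^{2^{l-1}}$ for $l\geq 1$. Then
\begin{equation}\label{growth}
m^l=o(d_l)\quad(l\geq 3),\qquad d_id_j=o(d_{i+j})\quad(i\geq 1,\ j\geq 2).
\end{equation}
For $k=2,\ldots,n+1$ we construct an ideal $\fa$ such that $w:=u\ch(\fa)$ and $e:=w+v$ have the following properties:
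\begin{enumerate}
\item[(i)] $e_l=O(1)$ for $l<k$.
\item[(ii)] If $k\leq n$, then $e_k/d_k$ lies in a fixed compact subset of the interior of $\cC^k$.
\item[(iii)] $w_l=O(d_l)$ for $l\geq 1$, and $w_l=o(d_l)$ for $l>k$.
\end{enumerate}
The case $k=n+1$ is the lemma.

We begin with $k=2$. For small $\e>0$, the class $B-\e H^2$ is a positive combination of distinct subvarieties $W_j$ of codimension $2$. By approximating the coefficients, we find positive integers $a_j$ and $N$ such that
\[
B':=B-\sum_j\frac{a_j^2}{2N^2}[W_j]
\]
lies in the interior of $\cC^2$. Put $\fb:=\prod_jI_{W_j}^{a_j}$. We let $m$ run through the multiples of $N$ and take $\fa:=\fb^{m/N}$.

Let $p$ be the blow-up of $\fb$. For large $t$ we have $Rp_\ast\cO(t)=\fb^t$, so the Riemann--Roch theorem \cite[Theorem 18.3]{Ful98} shows that $\ch_l(\fb^t)=O(t^l)$. Computing lengths at the generic points of the $W_j$ gives
\[
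\ch_1(\fb^t)=0,\qquad\ch_2(\fb^t)=-\sum_j\binom{ta_j+1}{2}[W_j].
\]
Thus $e_1=O(1)$, $e_2=m^2B'+O(m)$ and $w_l=O(m^l)$. This gives (i)--(iii) for large $m$.

Now assume (i)--(iii) for some $k\leq n$. By (ii), there is a fixed finite list of products $P_j=H_{j1}\cdots H_{jk}$ of very ample classes, one of which is $H^k$, such that
\[
e_k=\sum_jn_jP_j+O(1)
\]
with integers $C^{-1}d_k\leq n_j\leq Cd_k$. For each $j$ in turn, multiply $\fa$ by the ideal of the intersection of general members of $|n_jH_{j1}|,|H_{j2}|,\ldots,|H_{jk}|$. By \eqref{tor}, this multiplies $w$ by
\[
g:=\prod_j\Big(1-(1-e^{-n_jH_{j1}})\prod_{i=2}^k(1-e^{-H_{ji}})\Big).
\]
We have $g_0=1$ and $g_l=0$ for $0<l<k$, and
\[
g_k=-\sum_jn_jP_j,\qquad g_{k+1}=\frac12\sum_jn_j^2P_jH_{j1}+O(d_k),\qquad g_l=O(d_k^{\,l-k+1})\quad(l\geq k).
\]
Since $d_l=d_k^{\,2^{l-k}}$, we get $g_l=O(d_l)$, and $g_l=o(d_l)$ for $l\geq k+2$. By \eqref{growth},
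\[
(wg)_l=w_l+g_l\quad(1\leq l\leq k),\qquad(wg)_l=w_l+g_l+o(d_l)\quad(l>k).
\]
So (i) and (iii) hold for $k+1$. The new value of $e_{k+1}$ is
\[
\frac12\sum_jn_j^2P_jH_{j1}+o(d_{k+1}).
\]
Each term of the sum lies in $\cC^{k+1}$. One of them is a multiple of $H^{k+1}$, and all the coefficients are comparable to $d_k^2=d_{k+1}$. This proves (ii) for $k+1$.
\end{proof}

\subsection{Stability}
\begin{proof}[Proof of Proposition \ref{unbounded}]
Note that $r\geq 2$, since $B\neq 0$. Choose line bundles $A_i=m\xi_i+O(1)$, and a constant $C_0$ with $|\alpha\cdot A_i|\leq C_0$. Fix an integer $d>0$ with
\begin{equation}\label{choice of d}
d\,\alpha\cdot H>2r(r-1)C_0.
\end{equation}
Fix also an integer $c$ such that, with $M:=H^{\otimes cm}$, the line bundles $M\otimes A_i^{-1}$ are very ample for large $m$.

Let $\fa$ be an ideal cosupported in codimension at least $2$, to be chosen below. Take a general $D\in|dH|$ and general sections $s_i\in H^0(M\otimes A_i^{-1})$. We define
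\[
E:=\ker\Big((s_1,\ldots,s_r)\colon\ \fa A_1\oplus A_2\oplus\cdots\oplus A_r\longrightarrow M|_D\Big).
\]

\emph{Step 1: the Chern character.} Let $Y:=D\cap\{s_2=\cdots=s_r=0\}$, and set
\[
y:=\ch(\cO_Y)=(1-e^{-D})\prod_{i\geq 2}(1-e^{A_i-M}).
\]
The cokernel of the above map is $M|_Y/s_1(\fa A_1\cdot\cO_Y)$, and $s_1$ is a non-zero divisor on $Y$. By \eqref{tor}, the cokernel has Chern character $e^My-e^{A_1}\ch(\fa)y$. Hence $\ch(E)=u\ch(\fa)+v$, where
\[
u:=e^{A_1}(1-y),\qquad v:=\sum_{i\geq 2}e^{A_i}-e^M(1-e^{-D})+e^My.
\]
These classes do not depend on $\fa$, and
\[
u+v=\sum_ie^{A_i}-e^M(1-e^{-D})+(e^M-e^{A_1})y.
\]
The last term starts in degree $r+1\geq 3$, and the middle term is $O(m)$ in degree $2$. So $u$ and $v$ satisfy the hypotheses of Lemma \ref{correction}, and we take $\fa$ from that lemma. Then $\ch(E)$ is bounded and lies in a lattice. It is therefore constant along a subsequence of $m$.

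\emph{Step 2: stability.} We have $c_1(E)=\sum A_i-D$, so
\[
\mu_\alpha(E)\geq-C_0-\frac{\alpha\cdot D}{r}.
\]
Let $S\subset E$ have rank $0<s<r$. Consider the components $\det S\to A_I:=\bigotimes_{i\in I}A_i$, with $|I|=s$, of the induced map to $\Lambda^s(\bigoplus A_i)$.

Suppose that only one component $I$ is non-zero. Then $S$ is contained in the kernel of the map $\bigoplus_{i\in I}A_i\to M|_D$, which is surjective at the generic point of $D$. By \eqref{choice of d},
\[
\mu_\alpha(S)\leq C_0-\frac{\alpha\cdot D}{r-1}<\mu_\alpha(E).
\]

Otherwise, by the exchange lemma, there are non-zero components $I$ and $J$ which differ in exactly one element. The classes $A_I-c_1(S)$ and $A_J-c_1(S)$ are effective. Since $\alpha\in\cM(X)$, there is $c_0>0$ with $\alpha\cdot P\geq c_0\|P\|$ for all effective classes $P$. Thus
\[
2sC_0-2\alpha\cdot c_1(S)\geq c_0\|A_I-A_J\|\geq c_0\,m\min_{i\neq j}\|\xi_i-\xi_j\|-O(1).
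\]
So $\mu_\alpha(S)<\mu_\alpha(E)$ once $m$ is large, uniformly in $S$. Hence $E$ is $\alpha$-stable.

\emph{Step 3: unboundedness.} Some $\xi_i$ satisfies $\xi_i\cdot H^{n-1}>0$. Otherwise all these numbers vanish, because their sum is zero. The Hodge index theorem then gives $B\cdot H^{n-2}\leq 0$, which is impossible for a big class. The subsheaf $\fa A_i(-D)\subset E$ has first Chern class $m\xi_i+O(1)$. Therefore $\delta_{H^{n-1}}(E)\to\infty$, and the family is unbounded by (F1).
\end{proof}

\section{The criterion on threefolds}\label{sec threefold}
\begin{proof}[Proof of Theorem \ref{thm threefold}]
For an ample class $H$, the form $\xi\mapsto H\cdot\xi^2$ on $N^1(X)$ is non-degenerate with exactly one positive eigenvalue. So $\alpha=H\cdot\beta$ for a unique $\beta$. Moreover, $H\cdot\beta^2>0$ if and only if this form is negative definite on
\[
\alpha^\perp:=\{\xi\in N^1(X)\mid\alpha\cdot\xi=0\}.
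\]
This is an open condition on $(\alpha,H)$. If (2) holds, we may therefore take $H$ rational. Then (1) follows from Lemmas \ref{comparison} and \ref{nef} with $\Omega=H$, together with (F1).

Now assume that (2) fails. Let $\Sigma\subset N_1(X)$ be the convex hull of the compact set $\{\xi^2\mid\xi\in\alpha^\perp,\ \|\xi\|=1\}$. If $\Sigma$ were disjoint from the Mori cone $\NE(X)$, some nef class would be strictly negative on $\Sigma$. A nearby ample class would then give (2). Hence there are non-zero classes $\zeta_1,\ldots,\zeta_k\in\alpha^\perp$ with
\[
\sum_i\zeta_i^2\in\NE(X).
\]
By diagonalizing the tensor $\sum\zeta_i\otimes\zeta_i$, we may assume that they are linearly independent.

We claim that $\sum\zeta_i\theta_i$ is big for some $\theta_i\in N^1(X)$. If not, the subspace $\sum_i\zeta_i\cdot N^1(X)$ misses the interior of $\NE(X)$, so a non-zero nef class $P$ vanishes on it. Let $H$ be ample. Then $H\cdot P\cdot\zeta_i=0$ and $H\cdot P^2\geq 0$. By the Hodge index theorem, $H\cdot\zeta_i^2\leq 0$, with equality only if $\zeta_i$ is proportional to $P$. Since $H\cdot\sum\zeta_i^2\geq 0$, equality holds for all $i$. This gives $\alpha\cdot P=0$, contradicting $\alpha\in\cM(X)$. The claim is proved.

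For small $\e>0$, the classes $\zeta_i':=\zeta_i+\e\theta_i$ are linearly independent, and
\[
\sum_i\zeta_i'^{\,2}=\sum_i\zeta_i^2+2\e\Big(\sum_i\zeta_i\theta_i+O(\e)\Big)
\]
is big. By linear independence, there are classes $\alpha_\e\to\alpha$ with $\alpha_\e\cdot\zeta_i'=0$ for all $i$. Proposition \ref{unbounded}, applied to the $2k$ classes $\pm\zeta_i'$, shows that $\alpha_\e$ is not bounded. So (1) fails.
\end{proof}

\section{Examples}\label{sec examples}
\subsection{The blow-up of $\P^3$ at five points}
Let $X$ be as in Theorem \ref{thm counter} (1), with hyperplane class $H$ and exceptional divisors $E_1,\ldots,E_5$. Let $\ell:=H^2$, and let $e_i:=-E_i^2$ be the class of a line in $E_i$. We set
\[
\alpha:=25\ell-8\sum_ie_i,\qquad\xi:=8H-5\sum_iE_i,
\]
so that $\alpha\cdot\xi=200-200=0$.

The classes $\ell$, $\ell-e_i$ and $3\ell-\sum e_i$ are movable. They are represented by general lines, by lines through one of the points, and by twisted cubics through all five points. They span $N_1(X)$, and
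\[
\alpha=\frac12\ell+\frac14\sum_i(\ell-e_i)+\frac{31}{4}\Big(3\ell-\sum_ie_i\Big).
\]
Hence $\alpha\in\cM(X)$. On the other hand,
\[
\xi^2=64\ell-25\sum_ie_i=\frac{32}{5}\sum_{i<j}(\ell-e_i-e_j)+\frac35\sum_ie_i
\]
is a positive combination of curves which span $N_1(X)$, so it is big. Apply Proposition \ref{unbounded} to $\xi_i=t_i\xi$, where $t_1,\ldots,t_r$ are distinct real numbers with sum zero. This proves Theorem \ref{thm counter} (1).

\subsection{A toric fourfold}
We refer to \cite{CLS11} for toric geometry.

\subsubsection{The fan}
Let $(t,x_1,x_2,x_3)$ be coordinates on $\Z^4$. For $T\subset\{1,2,3\}$, let $v_T$ be the vector with $t=1$, with $x_i=1$ for $i\in T$, and with $x_i=0$ for $i\notin T$. We abbreviate $v_{\{1,2\}}$ to $v_{12}$, and so on. Put $p:=-v_\emptyset$ and $q:=-v_{123}$. Consider the convex functions
\[
\psi_1:=\max(0,-x_1,-x_2,-x_3),\qquad\psi_2:=\max(0,x_1-t,x_2-t,x_3-t).
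\]
The domains of linearity of $\psi_1+\psi_2$ form a complete projective fan. Its maximal cones are the following, where $\{i,j,k\}=\{1,2,3\}$:
\begin{enumerate}
\item[(a)] $\psi_1=\psi_2=0$: the cone over the cube with vertices $v_T$.
\item[(b)] $\psi_1=-x_i$, $\psi_2=0$: the cone spanned by $q$ and the $v_T$ with $i\notin T$.
\item[(c)] $\psi_1=0$, $\psi_2=x_j-t$: the cone spanned by $p$ and the $v_T$ with $j\in T$.
\item[(d)] $\psi_1=-x_i$, $\psi_2=x_j-t$: the cone spanned by $q,v_{jk},v_j,p$.
\end{enumerate}
The cones (d) are smooth, with dual basis $-x_i$, $x_k-x_i$, $x_j-x_k$, $x_j-t$.

We take the regular subdivision of this fan given by the height $2$ at $v_\emptyset$ and $v_{123}$, the height $-1$ at $v_1$, and the height $0$ at the other generators. The cube is then cut into six tetrahedra. Two of them are $\{v_\emptyset,v_1,v_2,v_3\}$ and $\{v_{123},v_{12},v_{13},v_{23}\}$. The other four divide the remaining octahedron around its diagonal $[v_1,v_{23}]$.

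The cube has normalized volume $6$, so all six tetrahedra are unimodular. In (b), each triangle of the face $x_i=0$ generates the lattice $\{x_i=0\}$, and $x_i(q)=-1$. So these cones become smooth. The same holds in (c), with $x_j-t$ in place of $x_i$.

We obtain a smooth projective toric fourfold $X$ with ten invariant divisors $D_u$. Every two-dimensional cone of its fan is spanned by a pair of one of the following types:
\begin{equation}\label{edges}
\{p,q\},\qquad\{p,v_T\}\ (|T|>0),\qquad\{q,v_T\}\ (|T|<3),\qquad\{v_T,v_{T'}\}\ \big(\big||T|-|T'|\big|\leq 1\big).
\end{equation}

The functions $\psi_1$ and $\psi_2$ define the nef divisors $P_1=D_q$ and $P_2=D_p$. They are the pullbacks of $\cO(1)$ under the toric morphisms $X\to\P^3$ given by the projections along $v_\emptyset$ and $v_{123}$. Thus $P_1^3$ is the class of a general fiber. It meets $D_{v_\emptyset}$ and $D_p$ once and misses the other invariant divisors. In the same way, $P_2^3$ meets only $D_{v_{123}}$ and $D_q$, each once.

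\subsubsection{Two divisors of degree zero}
Define an $\R^2$-valued function $f$ on the generators by $f(p)=f(q)=0$ and $f(v_T)=f_{|T|}$, where
\[
f_0=(1,0),\qquad f_1=(1,2),\qquad f_2=(-1,2),\qquad f_3=(-1,0).
\]
Set $(\zeta_1,\zeta_2):=\sum_uf(u)D_u$. Since $f_0+f_3=0$, we have
\begin{equation}\label{degree zero}
(P_1^3+P_2^3)\cdot\zeta_1=(P_1^3+P_2^3)\cdot\zeta_2=0.
\end{equation}
The two classes are linearly independent. Indeed, $\zeta_2$ is non-zero and effective, $P_1^3\cdot\zeta_2=0$, and $P_1^3\cdot\zeta_1=1$.

\begin{lem}\label{big}
The class $\zeta_1^2+\zeta_2^2$ is big.
\end{lem}
\begin{proof}
For each generator $u$, let $\lambda_u$ be a linear form with $\lambda_u(u)=|f(u)|^2$. Since $\sum_{u'}\lambda_u(u')D_{u'}=0$ in $N^1(X)$, we can eliminate the squares $D_u^2$ and obtain
\[
\zeta_1^2+\zeta_2^2=\sum_{\{u,u'\}}c(u,u')\,D_uD_{u'},\qquad c(u,u'):=2\langle f(u),f(u')\rangle-\lambda_u(u')-\lambda_{u'}(u).
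\]
Here the sum runs over the two-dimensional cones. The invariant surfaces $D_uD_{u'}$ span $N^2(X)$. So it suffices to make $c(u,u')$ positive for all the pairs in \eqref{edges}.

For small $\e>0$ we take $\lambda_p:=\e^2\sum_ix_i$ and $\lambda_q:=\e^2\sum_i(t-x_i)$. For $|T|=s$ we take
\[
\lambda_{v_T}:=|f_s|^2\bigg(t-\frac{1-\e}{s}\sum_{i\in T}(t-x_i)-\frac{1-\e}{3-s}\sum_{i\notin T}x_i\bigg),
\]
where a term with an empty sum is omitted. Then $c(p,q)=6\e^2$, and
\[
c(p,v_T)=\e|f_s|^2-\e^2s\quad(s>0),\qquad c(q,v_T)=\e|f_s|^2-\e^2(3-s)\quad(s<3).
\]
These numbers are positive. If $T\neq T'$ both have size $s$, then $\lambda_{v_T}(v_{T'})$ and $\lambda_{v_{T'}}(v_T)$ are less than $|f_s|^2$, so $c(v_T,v_{T'})>0$. Finally, if $|T|=s$ and $|T'|=s+1$, then
\[
c(v_T,v_{T'})\geq 2\langle f_s,f_{s+1}\rangle-|f_s|^2\Big(1-\frac{1-\e}{3-s}\Big)-|f_{s+1}|^2\Big(1-\frac{1-\e}{s+1}\Big).
\]
At $\e=0$ the right hand side equals $4/3$, $1$, $4/3$ for $s=0,1,2$ respectively. So it is positive for small $\e$.
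\end{proof}

\begin{proof}[Proof of Theorem \ref{thm counter} (2)]
First let $n=4$, and fix an ample class $H$ on $X$. For a small rational $\e>0$, set
\[
\alpha:=(P_1+\e H)^3+(P_2+\e H)^3\in\cM(X),\qquad\zeta_k':=\zeta_k-\frac{\alpha\cdot\zeta_k}{\alpha\cdot H}H.
\]
Then $\alpha\cdot\zeta_k'=0$, and $\zeta_k'\to\zeta_k$ as $\e\to 0$ by \eqref{degree zero}. So we may fix $\e$ such that $\zeta_1',\zeta_2'$ are linearly independent and, by Lemma \ref{big}, $\zeta_1'^{\,2}+\zeta_2'^{\,2}$ is big. For $r\geq 3$, the classes
\[
\xi_j:=\cos\frac{2\pi j}{r}\,\zeta_1'+\sin\frac{2\pi j}{r}\,\zeta_2'\qquad(j=1,\ldots,r)
\]
are distinct and satisfy $\sum\xi_j=0$ and $\sum\xi_j^2=\frac r2(\zeta_1'^{\,2}+\zeta_2'^{\,2})$. Proposition \ref{unbounded} now gives the assertion for $L_i:=N(P_i+\e H)$, where $N$ is a common denominator.

For $n=4+k$ with $k>0$, consider $X\times\P^k$ with hyperplane class $h$, and put $\alpha':=(L_1+h)^{n-1}+(L_2+h)^{n-1}$. There are constants $C_1,C_2>0$ such that
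\[
\alpha'\cdot(\xi+dh)=C_1\,\alpha\cdot\xi+C_2\,d\qquad(\xi\in N^1(X),\ d\in\R).
\]
Let $E$ be an $\alpha$-stable sheaf on $X$. Let $S$ be a non-zero subsheaf of smaller rank in its pullback, with $c_1(S)=\xi+dh$. Restriction to a general $\{x\}\times\P^k$ gives $d\leq 0$. Restriction to a general $X\times\{z\}$ gives $\alpha\cdot\xi/\rank S<\mu_\alpha(E)$. So the pullback of $E$ is $\alpha'$-stable. The pullback of an unbounded family is unbounded, and the proof is complete.
\end{proof}

\subsection{A $J$-polarization on a product}\label{sec product}
We show that Theorem \ref{thm J} is not contained in \cite[Theorem 6.8]{GRT16}. Let $Y=\P(\cO\oplus\cO(1)^{\oplus 2})$ over $\P^1$, with tautological class $H$ and fiber $F$, so that $H^3=2$ and $H^2F=1$. Its nef cone is spanned by $H$ and $F$, and its effective cone by $H-F$ and $F$. Take
\[
L=H+2F,\qquad[\omega]=\frac{5H+82F}{42}.
\]
Then $3[\omega]L^2=L^3=8$, and $L-[\omega]$ is ample. The class $[\eta]=L(L-2[\omega])$ has degrees $48/42$ on $H$ and $32/42$ on $F$. So \eqref{NM} holds, and $\xi:=H-\frac32F$ satisfies $[\eta]\cdot\xi=0$.

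On $X=Y^7$, the forms $\sum_k\chi_k$ and $\frac17\sum_k\omega_k$ solve \eqref{J}, where $k$ denotes the pullback from the $k$-th factor. By \eqref{diagonal}, the resulting $J$-polarization $\alpha$ vanishes on each $\xi_k$.

Any ample class on $X$ has the form $A=\sum_ks_k(H_k+t_kF_k)$ with $s_k,t_k>0$. Put $\Xi:=\sum_ks_k\xi_k\in\alpha^\perp$. Expanding $(A+\e\Xi)^n$, where $n=21$, gives
\[
n(n-1)\frac{A^{n-2}\Xi^2}{A^n}=\sum_{k\neq l}u_ku_l+\sum_kv_k,\qquad u_k=\frac{3(1+4t_k)}{2(2+3t_k)}\geq\frac34,\qquad v_k=\frac{6(t_k-1)}{2+3t_k}\geq-3.
\]
The right hand side is at least $42\cdot\frac{9}{16}-21>0$. So the form $A^{n-2}$ is not negative on $\alpha^\perp$, and $\alpha$ cannot be written as $A^{n-2}\beta$ with $A^{n-2}\beta^2>0$.

\section{Vector bundles}\label{sec bundles}
By (F1), Theorem \ref{thm bundles} is a consequence of the following estimate.

\begin{thm}\label{estimate}
Let $H$ be a very ample line bundle, $K\subset\cM(X)$ a compact set and $r\geq 1$. There is a constant $C$ such that
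\[
\delta_{H^{n-1}}(E)\leq C\,\|\Delta(E)\|^{1/2}
\]
for every vector bundle $E$ of rank $r$ which is $\alpha$-semistable for some $\alpha\in K$.
\end{thm}

We write $D\leq D'$ if $D'-D$ is pseudo-effective. Such inequalities are preserved by birational pullback and pushforward, and by intersecting with a product of $n-1$ nef classes. We use three properties of the volume function (see \cite[Sections 2.2 and 11.4]{Laz04}).
\begin{itemize}
\item It is continuous, homogeneous of degree $n$ and monotone, and it does not decrease under birational pushforward.
\item (Siu) If $P$ and $Q$ are nef, then $\vol(P-Q)\geq P^n-nP^{n-1}Q$.
\item (Fujita) If $L$ is big and $\e>0$, there are a birational morphism $\pi\colon X'\to X$ with $X'$ smooth and projective, and an ample rational class $A\leq\pi^\ast L$, such that $A^n\geq\vol(L)-\e$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{estimate}]
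Below, $C$ denotes constants depending only on $X,H,K,r$. Constants $C_E$ may also depend on $E$. Neither depends on $\e$. We omit pullbacks of divisor classes from the notation.

\emph{Step 1: approximation of the polarization.} There is $c_0>0$ such that $\alpha\cdot D\geq c_0\|D\|$ for all $\alpha\in K$ and all pseudo-effective $D$. Hence the function $D\mapsto\alpha\cdot D$ attains its minimum on $\{\vol(D)=1\}$ at some class $L$, and $\|L\|\leq C$. By minimality and homogeneity,
\begin{equation}\label{minimal}
\alpha\cdot D\leq 0\quad\Longrightarrow\quad\vol(L+D)\leq 1.
\end{equation}
For $0<\e<1/2$, take a Fujita approximation $\pi\colon X'\to X$ and $A$ of $L$, so that $A^n\geq 1-\e$. Since $A\leq L\leq CH$, we have $A^{n-1}H\leq C$. Siu's inequality then shows that $H\leq CA$. Consequently
\begin{equation}\label{mixed}
C^{-1}\leq A^jH^{n-j}\leq C\qquad(0\leq j\leq n).
\end{equation}

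\emph{Step 2: the pullback is almost semistable.} We claim that
\begin{equation}\label{almost}
\delta_{A^{n-1}}(\pi^\ast E)\leq C_E\sqrt{\e}.
\end{equation}
Choose $k$, depending on $E$, such that $E$ is a subbundle of $\cO(kH)^{\oplus N}$ and $kH-c_1(E)/r$ is nef. Let $S\subset\pi^\ast E$ be a saturated subsheaf of rank $s$ with $A^{n-1}\cdot\nu(S)>0$.

Outside a set of codimension $2$, the sheaf $S(-kH)$ is a subbundle of $\cO^{\oplus N}$. It therefore defines a rational map from $X'$ to a Grassmannian. Resolve this map by $p\colon X''\to X'$, and let $Q$ be the pullback of the Pl\"ucker class. Then $Q$ is nef and $p_\ast Q=skH-c_1(S)$. The class $P:=s(kH-c_1(E)/r)$ is nef as well, and
\[
p_\ast(P-Q)=\nu(S).
\]

The morphism $\pi$ is an isomorphism over the complement of a subset of codimension $2$ in $X$. Hence $\pi_\ast\nu(S)=\nu(S_0)$ for a subsheaf $S_0\subset E$. Semistability gives $\alpha\cdot\nu(S_0)\leq 0$. By \eqref{minimal} and Siu's inequality, for $0<t\leq 1$ we have
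\[
1\geq\vol\big(L+t\nu(S_0)\big)\geq\vol(A+tP-tQ)\geq(A+tP)^n-nt(A+tP)^{n-1}Q.
\]
Now $P\leq C_EA$, and $A^{n-1}Q<A^{n-1}P\leq C_E$ by the choice of $S$. Expanding the right hand side, we get
\[
1\geq 1-\e+nt\,A^{n-1}\cdot\nu(S)-C_Et^2.
\]
Taking $t=\sqrt\e$ proves \eqref{almost}.

\emph{Step 3: change of polarization.} On $X'$, set
\[
\gamma_j:=A^{n-1-j}H^j\quad(0\leq j\leq n-1),\qquad\Omega_j:=A^{n-2-j}H^j\quad(0\leq j\leq n-2).
\]
Then $\gamma_j=\Omega_jA$ and $\gamma_{j+1}=\Omega_jH$. Lemma \ref{nef} applies with $\beta=A$. By \eqref{mixed}, the constants $a$ and $b$ lie between $C^{-1}$ and $C$.

Since $E$ is locally free, $\Delta(\pi^\ast E)=\pi^\ast\Delta(E)$. The class $\pi_\ast\Omega_j$ is an effective rational $2$-cycle of $H$-degree at most $C$. Integrating over it smooth forms which represent a basis of $N^2(X)$, we find
\[
|\Delta(\pi^\ast E)\cdot\Omega_j|\leq C\|\Delta(E)\|.
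\]
Lemma \ref{comparison} therefore gives
\[
\delta_{\gamma_{j+1}}(\pi^\ast E)\leq C\big(\delta_{\gamma_j}(\pi^\ast E)+\|\Delta(E)\|^{1/2}\big).
\]
Every subsheaf of $E$ generates a subsheaf of $\pi^\ast E$ with the same rank and the same $H$-degree. Iterating the last inequality and using \eqref{almost}, we conclude that
\[
\delta_{H^{n-1}}(E)\leq\delta_{\gamma_{n-1}}(\pi^\ast E)\leq C\big(C_E\sqrt\e+\|\Delta(E)\|^{1/2}\big).
\]
Letting $\e\to 0$ completes the proof.
\end{proof}

\begin{rk}
In particular, a vector bundle with $\Delta(E)=0$ in $N^2(X)$ which is semistable for one class in $\cM(X)$ is semistable for every ample line bundle. The identity $\Delta(\pi^\ast E)=\pi^\ast\Delta(E)$ has no analogue for the torsion-free pullback of a singular sheaf. Theorem \ref{thm counter} shows that this restriction is essential.
\end{rk}

\end{document}
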